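\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{corA}{Corollary \ref{cor:alg}}
\newtheorem*{corB}{Corollary \ref{cor:racg}}
\newtheorem*{corC}{Corollary \ref{cor:univ}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}{Question}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator{\Th}{Th}

\title{Surface subgroups of Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which finitely generated Coxeter groups contain the fundamental group of a closed hyperbolic surface. In the first part of the paper we describe three configurations in the Coxeter diagram and construct a surface subgroup from each of them. In the second part we prove that, in their absence, every finitely generated subgroup without $\BZ^2$ is virtually free. It follows that the existence of a surface subgroup is decidable, and that a Coxeter group containing any one-ended hyperbolic group contains a surface group. As an application, we show that among partially commutative groups the existence of a surface subgroup depends only on the universal theory.
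\end{abstract}

\maketitle

\section{Introduction}

Coxeter groups are defined by labelled graphs, and one would like to read off from the graph which groups they contain. Recall that a \emph{Coxeter system} $(W,V)$ is given by a presentation
$$
W=\langle V\mid v^2=1,\ (uv)^{m(u,v)}=1\rangle,
$$
where $V$ is finite, $m(u,v)=m(v,u)\in\{2,3,\dots,\infty\}$ for $u\ne v$, and the label $\infty$ imposes no relation. The system is \emph{right-angled} if all labels are $2$ or $\infty$. The partially commutative (pc) group, or right-angled Artin group, $\GG(\Delta)$ of a finite graph $\Delta$ has finite index in a right-angled Coxeter group \cite{DJ}.

Embeddings between pc groups were studied by Kim and Koberda \cite{KK}, and by Casals-Ruiz \cite{CR}, who solved the Embedding Problem for $2$-dimensional targets and related it to universal equivalence. That problem was posed by Crisp, Sageev and Sapir \cite{CSS} in the course of studying one of the basic obstructions to embeddability, the presence of a surface group. Here and below, a \emph{surface group} is the fundamental group of a closed orientable surface of genus at least $2$. We study this obstruction for all Coxeter groups.

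\begin{question}[cf.\ \cite{GLR,CSS,Kim2}]\label{q1}
Which Coxeter groups contain a surface group? Can this be decided from the labels?
\end{question}

\begin{question}[cf.\ \cite{CSS}]\label{q2}
If a Coxeter group contains no surface group, is each of its hyperbolic subgroups virtually free?
\end{question}

Gordon, Long and Reid \cite{GLR} proved that a Coxeter group which is not virtually free contains a surface group or $\BZ^2$. This settles Question \ref{q1} for hyperbolic Coxeter groups, but gives no information once $\BZ^2$ is present. For pc groups, surface subgroups are produced by long induced cycles \cite{SDS} and by their complements \cite{Kim1}, and the graphs with at most eight vertices are classified in \cite{CSS}. Kim \cite{Kim2} classified the right-angled Coxeter groups with at most seven generators.

We answer both questions, with no restriction on the labels.

\begin{thmA}
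For a Coxeter system $(W,V)$ the following are equivalent:
\begin{enumerate}
\item $W$ contains a surface group;
\item $W$ has a finitely generated subgroup which does not contain $\BZ^2$ and is not virtually free;
\item $(W,V)$ contains a simplex, a belt or a chain {\rm(}see Definitions {\rm\ref{def:belt}} and {\rm\ref{def:chain})}.
\end{enumerate}
\end{thmA}

The three configurations correspond to three sources of surfaces. A simplex gives a lattice in a real hyperbolic space. A belt gives a simplex or a reflection subgroup generated by the sides of a hyperbolic polygon. A chain gives a surface assembled from pieces, each of which is embedded diagonally in a direct product of two parabolic subgroups.

\begin{corA}
There is an algorithm that decides whether a given Coxeter group contains a surface group. If it does not, then all its hyperbolic subgroups are virtually free.
\end{corA}

Recall that a graph is \emph{weakly chordal} if neither it nor its complement has an induced cycle of length at least $5$. A chain needs at least eight generators, so the next statement contains Kim's classification.

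\begin{corB}
A right-angled Coxeter group contains a surface group if and only if its commutation graph is not weakly chordal or contains a chain.
\end{corB}

Since surface groups are limit groups, there is no formal reason for the universal theory of a group to detect surface subgroups. Combining our criterion with the main model-theoretic result of \cite{CR}, we show that for pc groups it does.

\begin{corC}
If $\Th_\exists(\GG(\Delta))\subset\Th_\exists(\GG(\Lambda))$ and $\GG(\Delta)$ contains a surface group, then so does $\GG(\Lambda)$.
\end{corC}

Let us comment on the origin of the ideas. The definition of a belt is modelled on Hayward's theorem on separators in weakly chordal graphs \cite{Hay}. The pieces of a chain generalise the six-vertex example $P_2(6)$ of \cite{CSS}, and we glue them by a version of the doubling argument of that paper. The proof of (2)$\Rightarrow$(3) starts from the familiar fact, also used in \cite{CSS}, that a torsion-free subgroup of a direct product which does not contain $\BZ^2$ embeds in a factor. We keep track of all the factors in which it embeds and enlarge them until a chain appears.

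\section{Basics on Coxeter groups}\label{sec:pre}

Our general reference is \cite{Hum}. We use two graphs with vertex set $V$. In the graph $\Gamma$, distinct generators are \emph{adjacent} if their label is finite. The words \emph{connected} and \emph{clique} always refer to $\Gamma$, and connected sets are non-empty. In the \emph{diagram}, two generators are joined if they do not commute. A set $X\subset V$ is \emph{irreducible} if it is connected in the diagram, and the \emph{factors} of $X$ are its maximal irreducible subsets.

The subgroup $W_X=\langle X\rangle$ is the direct product of the subgroups generated by the factors of $X$, and $W_X\cap W_Y=W_{X\cap Y}$. We call $X$ \emph{spherical} if $W_X$ is finite. An irreducible set is \emph{affine} if it generates a Euclidean simplex reflection group. Proper subsets of an affine set are spherical.

Let $N(X)$ be the set of vertices outside $X$ with a neighbour in $X$, and put $N[X]=X\cup N(X)$. Two sets are \emph{remote} if they are disjoint and all labels between them are $\infty$. Let $X^\perp$ be the set of vertices outside $X$ that commute with every element of $X$, and put $\st(X)=X\cup X^\perp$. If $F$ is a union of factors of $X$, then $\st(X)\subset\st(F)$. An irreducible subset of $\st(F)$ lies in $F$ or in $F^\perp$. For every $D\subset V$ we have
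\begin{equation}\label{eq:split}
W=W_{N[D]}\ast_{W_{N(D)}}W_{V\setminus D}.
\end{equation}
We fix a torsion-free normal subgroup $W^0$ of finite index in $W$, which exists by Selberg's lemma.

\medskip

The group $W$ acts faithfully on the real vector space with basis $\{\alpha_v\}_{v\in V}$. It preserves the symmetric form given by $\langle\alpha_v,\alpha_v\rangle=1$ and $\langle\alpha_u,\alpha_v\rangle=-\cos(\pi/m(u,v))$. For a root $\gamma$, let $r_\gamma$ be its reflection and let $\mathcal U_\gamma=\{w\in W\mid w^{-1}\gamma<0\}$ be its half-space. Then $w\,\mathcal U_\gamma=\mathcal U_{w\gamma}$, and the complement of $\mathcal U_\gamma$ is $\mathcal U_{-\gamma}=r_\gamma\mathcal U_\gamma$. We use the following standard facts.
\begin{itemize}
\item[(R1)] Suppose that the product of any two members of a set of positive roots is $-\cos(\pi/m)$ with $m\ge2$ an integer, or is at most $-1$. Then their reflections form a Coxeter system for the group they generate, with labels $m$ and $\infty$ respectively \cite{Dyer}.
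\item[(R2)] If $\gamma\ne\pm\delta$, then $r_\gamma r_\delta$ has finite order if and only if $|\langle\gamma,\delta\rangle|<1$. If $\langle\gamma,\delta\rangle\ge1$, then one of $\mathcal U_\gamma$, $\mathcal U_\delta$ contains the other \cite{BH}.
\item[(R3)] If a positive root $\gamma$ is not in the span of $\{\alpha_v\}_{v\in L}$, then $w\gamma>0$ for all $w\in W_L$. In particular, $W_L\cap\mathcal U_\gamma=\emptyset$.
\end{itemize}

Let $Z$ be irreducible and $v_1\in Z$. Enumerate $Z$ as $v_1,\dots,v_k$ so that all initial segments are irreducible, and put $\beta_j=v_j\cdots v_2\alpha_{v_1}$. Since $2\cos(\pi/m)\ge1$ for $m\ge3$, induction gives
\begin{equation}\label{eq:beta}
\beta_j=\beta_{j-1}+c_j\alpha_{v_j}\quad\hbox{with } c_j\ge1.
\end{equation}

\begin{lemma}\label{lem:dihedral}
Let $\gamma_1,\gamma_2,\beta$ be roots with $\langle\gamma_1,\gamma_2\rangle\le-1$, and suppose that the numbers $\langle\beta,\gamma_i\rangle$ are non-positive and not both zero. Then $(r_{\gamma_1}r_{\gamma_2})^k\beta=\beta+a_k\gamma_1+b_k\gamma_2$, where $a_k,b_k\to+\infty$.
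\end{lemma}
\begin{proof}
Put $\kappa=-2\langle\gamma_1,\gamma_2\rangle\ge2$ and $p_i=-2\langle\beta,\gamma_i\rangle$. Applying the two reflections alternately, we obtain coefficients satisfying $x_{j+1}=p+\kappa x_j-x_{j-1}$, where $x_{-1}=x_0=0$ and $p$ alternates between $p_2$ and $p_1$. By induction, $x_j\ge 0$ and $x_{j+1}-x_j\ge x_j-x_{j-1}+p$. Hence $x_j\to\infty$.
\end{proof}

We now define the three configurations.

\begin{defn}\label{def:belt}
A \emph{simplex} is an irreducible clique which is neither spherical nor affine. A \emph{belt} consists of two remote connected sets $D,D'$ and a non-spherical irreducible set $Y\subset N(D)\cap N(D')$ such that $D\cap Y^\perp=\emptyset$.
\end{defn}

\begin{defn}\label{def:chain}
A \emph{chain} of length $n\ge1$ consists of sets $K_0,\dots,K_n\subset V$, two distinct factors $A_i,B_i$ of $K_{i-1}\cup K_i$ for each $1\le i\le n$, and vertices $t_0,\dots,t_n,s_1,\dots,s_{n+1}$, such that:
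\begin{itemize}
\item[(C1)] for $1\le i\le n$ we have $t_i\in A_i\subset K_{i-1}$ and $s_i\in B_i\subset K_i$, and the sets $A_i\cap K_i$ and $B_i\cap K_{i-1}$ are non-spherical;
\item[(C2)] $t_0\in K_0^\perp$ and $s_{n+1}\in K_n^\perp$;
\item[(C3)] $t_j$ and $s_i$ are remote whenever $j<i$.
\end{itemize}
\end{defn}

\begin{example}
Take a linear diagram with consecutive vertices $y,x,t_1,s_2,t_0,s_1,x',y'$ and labels $\infty,m,\infty,\infty,\infty,m',\infty$, where $m,m'\ge3$. It is a chain with $A_1=\{y,x,t_1\}$, $B_1=\{s_1,x',y'\}$, $K_0=A_1\cup\{x',y'\}$ and $K_1=B_1\cup\{x,y\}$. For $m=m'=\infty$ the graph $\Gamma$ is the complement of a path, and so is weakly chordal.
\end{example}

Given a chain, put $T_i=\{t_0,\dots,t_i\}$ and $S_i=\{s_{i+1},\dots,s_{n+1}\}$. A vertex of $K_i$ either lies in $A_i\subset K_{i-1}$ or commutes with $t_i$. By induction, every vertex of $K_i$ has a neighbour in $T_i$, and $T_i$ is connected. The same holds for $S_i$. Since $T_i$ and $S_i$ are remote, $K_i$ meets neither of them, and so
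\begin{equation}\label{eq:K}
K_i\subset N(T_i)\cap N(S_i).
\end{equation}
In particular the $t_i$ are distinct, and $n<|V|$.

\section{Constructing surface subgroups}\label{sec:constr}

In this section we show that each of the three configurations produces a surface subgroup.

\subsection{Simplices}

\begin{prop}\label{prop:simplex}
If $(W,V)$ contains a simplex, then $W$ contains a surface group.
\end{prop}
\begin{proof}
Let $X$ be a minimal simplex. All factors of proper subsets of $X$ are spherical or affine. Therefore $W_X$ is generated by the reflections in the facets of a simplex of finite volume in $\mathbb H^d$, where $d=|X|-1\ge 2$; see \cite[\S6.8]{Hum} and \cite{Max}. If $d=2$, the triangle is compact because its labels are finite, and we are done.

Suppose that $d\ge3$, and let $\Pi\cong\mathbb H^3$ be spanned by a $3$-dimensional face. Then $\Pi$ is tiled by translates of finitely many faces, and an element taking one tile to another preserves $\Pi$. So the stabiliser of $\Pi$ in $W_X\cap W^0$ acts freely on $\Pi$ with finite covolume. The fundamental group of a hyperbolic $3$-manifold of finite volume contains a surface group, by \cite{KM} in the closed case and by \cite{CLR} in the cusped case.
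\end{proof}

\subsection{Belts}

A Coxeter system whose graph $\Gamma$ is a cycle of length at least $4$ is the reflection group of a compact polygon. This polygon is hyperbolic unless it is a square with all labels equal to $2$.

\begin{prop}\label{prop:belt}
If $(W,V)$ contains a belt, then $W$ contains a surface group.
\end{prop}
\begin{proof}
Assume that $W$ contains no surface group. Let $D,D'$ be remote connected sets and let $Y\subset N(D)\cap N(D')$ be irreducible and non-spherical. We show that $D$ meets $Y^\perp$.

\smallskip
\emph{Case 1: $Y$ contains two remote vertices $x,y$.} We use induction on $|Y|$. If $Y=\{x,y\}$, then shortest paths from $x$ to $y$ through $D$ and through $D'$ form an induced cycle. It must be a square with labels $2$, as required.

Let $|Y|\ge3$. Choose a spanning tree of the diagram of $Y$ containing the edge $xy$, and a leaf $c\ne x,y$ of this tree. Put $Y'=Y\setminus\{c\}$. By induction, both $D$ and $D'$ meet $Y'^\perp$. Choose a shortest path $t,d_1,\dots,d_k,c$ with $t\in D\cap Y'^\perp$ and $d_i\in D$, and a similar path $t',d'_1,\dots,d'_l,c$ through $D'$. Together they form an induced path from $t$ to $t'$. Its interior $R$ is disjoint from $\st(Y')$.

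Removing the edge $xy$ from the tree divides $Y'$ into irreducible sets $Y_1\ni x$ and $Y_2\ni y$. By \eqref{eq:beta}, there are roots $\gamma_i$ supported on $Y_i$ whose coefficients on $Y_i$ are all at least $1$. Then $\langle\gamma_1,\gamma_2\rangle\le-1$, and for $u\in R$ the numbers $\langle\alpha_u,\gamma_i\rangle$ are non-positive and not both zero. By Lemma \ref{lem:dihedral}, a large power $g$ of $r_{\gamma_1}r_{\gamma_2}$ satisfies
$$
g\alpha_v>0\quad\hbox{and}\quad\langle\alpha_u,g\alpha_v\rangle\le-1\quad\hbox{for all }u,v\in R.
$$
Moreover, $g$ fixes $\alpha_t$ and $\alpha_{t'}$. By (R1), the set $\{t,t'\}\cup R\cup gRg^{-1}$ is a Coxeter system for a subgroup of $W$. Its graph is a cycle of length $2(k+l+2)$, made of two copies of our path. Hence $k=l=0$ and $m(t,c)=2$. Thus $t\in Y^\perp$.

\smallskip
\emph{Case 2: $Y$ is a clique.} Shrink $D$ to a minimal connected set with $Y\subset N(D)$. Suppose that $|D|\ge2$, and choose $t\in D$ so that $D_1=D\setminus\{t\}$ is connected. By minimality, both $Y\setminus N(t)$ and $Y\setminus N(D_1)$ are non-empty, and they are disjoint. Let $z_0,\dots,z_k$ be a shortest path in the diagram of $Y$ from the first set to the second. The set $\{t,z_0,\dots,z_{k-1}\}$ is irreducible, contains the remote pair $t,z_0$, and lies in $N(z_k)\cap N(D_1)$. Since $z_k$ is remote from $D_1$, Case 1 shows that $z_k$ commutes with $z_{k-1}$, a contradiction.

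So $D=\{t\}$. If $t\notin Y^\perp$, then $Y\cup\{t\}$ is a simplex, contrary to Proposition \ref{prop:simplex}.
\end{proof}

\subsection{Chains}

We first construct free subgroups that meet given parabolic subgroups as little as possible.

\begin{lemma}\label{lem:free}
Let $Z$ be irreducible, and for $j=1,2$ let $L_j\subsetneq Z$ and $1\ne y_j\in W^0\cap W_{L_j}$. Then there are $p_1,p_2\in W_Z$ and $z\in W^0\cap W_Z$ such that $a_1=p_1y_1p_1^{-1}$, $a_2=p_2y_2p_2^{-1}$ and $z$ freely generate a group $F$, and
$$
F\cap p_jW_{L_j}p_j^{-1}=\langle a_j\rangle,\qquad j=1,2.
$$
\end{lemma}
\begin{proof}
We work in the system $(W_Z,Z)$. Taking $v_1\notin L_j$ in \eqref{eq:beta}, we see that the positive roots outside the span of $\{\alpha_v\}_{v\in L_j}$ span the whole space. Since $y_j$ has infinite order, one of them, say $\gamma_j$, has an infinite orbit under $y_j$. Put $\mathcal U_j=\mathcal U_{\gamma_j}$.

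Let $k\ne0$. The product of the reflections in $\gamma_j$ and $y_j^k\gamma_j$ is a non-trivial element of $W^0$, so it has infinite order. The half-spaces $\mathcal U_j$ and $y_j^k\mathcal U_j$ are distinct. They miss $W_{L_j}$ by (R3), and are at the same distance from it in the Cayley graph. Hence they are not nested. By (R2), $\langle\gamma_j,y_j^k\gamma_j\rangle\le-1$. Since neither half-space contains $1$, (R2) also gives $\mathcal U_j\cap y_j^k\mathcal U_j=\emptyset$.

We claim that $\mathcal U_1$ contains a translate of $\mathcal U_2$. By Lemma \ref{lem:dihedral}, applied to $y_1\gamma_1,y_1^2\gamma_1,\gamma_1$, the function $\langle\gamma_1,\cdot\rangle$ is unbounded on the orbit of $\gamma_1$. The orbit of $\gamma_2$ spans the whole space, since $Z$ is irreducible. So $\gamma_1$ is a linear combination of roots in that orbit, and there is a root $\delta$ in the orbit of $\gamma_2$ with $|\langle\gamma_1,\delta\rangle|>1$. By (R2), one of the half-spaces of $\delta$ lies in $\mathcal U_1$ or in its complement. Applying $r_{\gamma_1}$ if necessary proves the claim.

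The half-spaces $y_1^k\mathcal U_1$ are pairwise disjoint, and every half-space is a translate of its complement. So we can choose $p_1,p_2,p_3$ such that the sets
$$
X_1=p_1\mathcal U_1^c,\qquad X_2=p_2\mathcal U_2^c,\qquad X_3=p_3\mathcal U_1^c
$$
are pairwise disjoint. Put $z=a_3=p_3y_1p_3^{-1}$. Non-trivial powers of $a_j$ map the complement of $X_j$ into $X_j$, so $a_1,a_2,a_3$ are free by ping-pong.

Let $j\in\{1,2\}$ and suppose that $f\in F\setminus\langle a_j\rangle$ lies in $p_jW_{L_j}p_j^{-1}$. We may assume that $f$ neither begins nor ends with a power of $a_j$. Since $p_j\in X_j$, we get $fp_j\notin X_j$. But $fp_j\in p_jW_{L_j}\subset X_j$, a contradiction.
\end{proof}

We consider oriented surfaces with one base point on each of some disjoint curves, including all the boundary curves. A \emph{labelling} is a homomorphism from the fundamental groupoid on these base points to $W$. It is \emph{$L$-clean} along some boundary curves if every path between their base points with label in $W_L$ is homotopic, relative to its endpoints, into one of these curves. If in addition the labels of the curves have infinite order, then the labelling is injective on the fundamental group.

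Let $Q$ be the surface of genus one with four boundary curves $c^\pm,d^\pm$. A labelling of $Q$ has \emph{type} $(x,y)$ if the oriented boundary loops $c^\pm$ and $d^\pm$ have labels $x^{\pm1}$ and $y^{\pm1}$. Labellings of type $(x,y)$ with values in $\langle x,y\rangle$ always exist: record the crossings with two disjoint arcs, joining $c^+$ to $c^-$ and $d^+$ to $d^-$.

\begin{lemma}\label{lem:piece}
Under the hypotheses of Lemma {\rm\ref{lem:free}}, there is $1\ne x\in W^0\cap W_Z$ such that, for each $j=1,2$, there is a labelling of $Q$ in $W_Z$ of type $(x,y_j)$ which is $L_j$-clean along $d^+\cup d^-$.
\end{lemma}
\begin{proof}
Put $x=[a_1,a_2]z^2$. Identify $F$ with the fundamental group of the connected sum of a torus and a projective plane with a disc removed. The boundary represents $x$, and $a_1,a_2$ are two-sided simple curves in the torus. The orientable double cover has genus two and two boundary curves. Cutting it along one lift of $a_j$, we obtain $Q$. This gives an embedding $\pi_1(Q)\to F$ under which the boundary curves are conjugate in $F$ to $x^{\pm1}$ and $a_j^{\pm1}$.

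Join the base point of $\pi_1(Q)$ to the boundary base points by arcs. Label the arcs to $c^\pm$ by suitable elements of $F$, and those to $d^\pm$ by suitable elements of $Fp_j$. We obtain a labelling of type $(x,y_j)$ in which paths between the base points of $d^\pm$ have labels in $p_j^{-1}Fp_j$.

If the label of such a path lies in $W_{L_j}$, then it is a power of $y_j$. By injectivity, the path conjugates the boundary loop at its end to the boundary loop at its start, or to its inverse. Distinct boundary lines of the universal cover of $Q$ have distinct stabilisers, so the path is homotopic into the boundary.
\end{proof}

\begin{prop}\label{prop:chain}
If $(W,V)$ contains a chain of length $n$, then $W$ contains the surface group of genus $2n+1$.
\end{prop}
\begin{proof}
Put $M_i=N(T_i)$. For each $i$ and each factor $Z$ of $K_i$ we choose $w_{i,Z}\in W^0\cap W_Z$, non-trivial if $Z$ is non-spherical, and we set $w_i=\prod_Zw_{i,Z}$. The choice is by induction on $|Z|$. It is arbitrary unless $Z=A_{i+1}$ or $Z=B_i$.
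\begin{itemize}
\item If $Z=A_{i+1}$, let $L=Z\cap M_{i+1}$ and let $y$ be the projection of $w_{i+1}$ to $W_Z$.
\item If $Z=B_i$, let $L=Z\cap M_{i-1}$ and let $y$ be the projection of $w_{i-1}$ to $W_Z$.
\end{itemize}
In each case $L\ne Z$, since $L$ misses $t_{i+1}$ or $s_i$. By \eqref{eq:K}, $y$ is a product of elements attached to factors contained in $L$. These have already been chosen, and $y\ne1$ by (C1). We thus have one or two pairs $(L,y)$, and we let $w_{i,Z}$ be the element $x$ given for them by Lemma \ref{lem:piece}.

For $1\le i\le n$, let $Q_i$ be a copy of $Q$. We give it a labelling of type $(w_{i-1},w_i)$ in $W_{K_{i-1}\cup K_i}$, one factor at a time. In the factors $A_i$ and $B_i$ we use Lemma \ref{lem:piece}, interchanging the two pairs of boundary curves in the case of $B_i$. In the other factors we use any labelling of the right type. Projecting to $W_{A_i}$, we see that $Q_i$ is $M_i$-clean along the curves labelled $w_i^{\pm1}$. Projecting to $W_{B_i}$, we see that it is $M_{i-1}$-clean along the curves labelled $w_{i-1}^{\pm1}$.

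Let $Q_0$ be an annulus with boundary labels $w_0^{\pm1}$ and a transverse arc labelled $t_0$. Define $Q_{n+1}$ similarly, using $w_n$ and $s_{n+1}$. These labellings exist by (C2), and are $M_0$-clean and $M_n$-clean respectively. Glue $Q_i$ to $Q_{i+1}$ along the two curves labelled $w_i^{\pm1}$, matching the labels, and put $\Sigma_i=Q_0\cup\dots\cup Q_i$. Then $\Sigma_{n+1}$ is closed and orientable, with Euler characteristic $-4n$.

We prove by induction that $\Sigma_i$ is $M_i$-clean along its boundary for $i\le n$. Assume this for $i$. The labels of $\Sigma_i$ lie in $W_{N[T_i]}$, and those of $Q_{i+1}$ lie in $W_{V\setminus T_i}$. Write a path in $\Sigma_{i+1}$ between base points of $Q_{i+1}$, up to homotopy, as
$$
\sigma_0\tau_1\sigma_1\cdots\tau_k\sigma_k,
$$
where the $\sigma_j$ lie in $Q_{i+1}$, the $\tau_j$ lie in $\Sigma_i$, and $k$ is minimal. By cleanness, the labels of the $\tau_j$, and of the $\sigma_j$ with $0<j<k$, are not in $W_{M_i}$. If $k\ge1$, the normal form theorem for \eqref{eq:split} shows that the label of the path is not in $W_{V\setminus T_i}$.

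Hence every such path with label in $W_{V\setminus T_i}$ is homotopic into $Q_{i+1}$. For $i<n$ this gives the step of induction, because $M_{i+1}\subset V\setminus T_i$. For $i=n$ it shows that a loop with trivial label is homotopic into the annulus $Q_{n+1}$, and so is trivial.
\end{proof}

\section{Subgroups without $\BZ^2$}\label{sec:nec}

The goal of this section is the following converse.

\begin{thm}\label{thm:free}
Suppose that $(W,V)$ contains no simplex, no belt and no chain. Then every torsion-free, freely indecomposable subgroup of $W$ which does not contain $\BZ^2$ is cyclic.
\end{thm}

We assume throughout the section that $(W,V)$ satisfies the hypothesis and that $G\le W$ is a non-cyclic subgroup of this kind. The letter $H$ always denotes a conjugate of $G$.

The outline is as follows. When $H$ crosses a splitting \eqref{eq:split}, we show by induction that the far side contains one half of a chain (Proposition \ref{prop:cap}). To attach one more piece we need two commuting factors, each lying on the boundary of a region that already contains half of a chain. They are found by an extremal argument (Lemma \ref{lem:main}), which also supplies the final contradiction.

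\subsection{Caps and good sets}

A \emph{cap} of length $n\ge0$ is defined like a chain, but with the vertex $s_{n+1}$ and the conditions on it omitted. Its \emph{front} is $K_n$, and it \emph{lies in} $D$ if $t_0,\dots,t_n\in D$. Thus a cap of length $0$ is a vertex commuting with its front. The next two rules follow from the definition.
\begin{itemize}
\item \emph{Extension.} Suppose that $D$ contains a cap with front $K'$. Let $A\subset K'$ and $B\subset K$ be distinct factors of $K\cup K'$ such that $A\cap K$ and $B\cap K'$ are non-spherical and $B\not\subset N[D]$. Then, for any $t\in A$, the set $D\cup\{t\}$ contains a cap of positive length with front $K$.
\item \emph{Gluing.} Two caps with the same front which lie in remote sets, and are not both of length $0$, form a chain. To see this, reverse the second cap, interchanging $A$ with $B$ and $s$ with $t$.
\end{itemize}

\begin{defn}
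Let $Y$ be irreducible and non-spherical. We call $Y$ \emph{good} if every connected set $D$ with $Y\subset N(D)$ meets $Y^\perp$. We call $Y$ \emph{split} if there are remote connected sets $D,D'$ with $Y\subset N(D)\subset\st(Y)$ and $Y\subset N(D')$.
\end{defn}

\begin{lemma}\label{lem:good}\
\begin{enumerate}
\item If $Y$ is split and $E$ is a connected set disjoint from $\st(Y)$, then some vertex of $Y^\perp$ is remote from $E$. Moreover, $Y$ is good.
\item Let $X\subset\st(P)$, and let $y,w\in P^\perp$ lie in different components of $\Gamma\setminus X$. Then the factor $Z$ of $P^\perp$ containing $y$ and $w$ is good.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) As there are no belts, both $D$ and $D'$ meet $Y^\perp$. The set $E$ misses $N(D)$, so it is contained in $D$ or remote from $D$. This gives the required vertex $x$. If $Y\subset N(E)$, then $E$, $\{x\}$ and $Y$ form a belt. Hence $Y$ is good.

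(2) A connected set disjoint from $\st(Z)$ misses $X$, so it cannot be adjacent to both $y$ and $w$.
\end{proof}

\begin{lemma}\label{lem:triangle}
Let $D$ be connected and $u\in D$. Let $J\subset N(D)$ be a set commuting with $u$ whose factors are non-spherical. If a good factor $Y$ of $N(D)$ contains a factor of $J$, then $D$ contains a cap with front $Y\cup J$.
\end{lemma}
\begin{proof}
We use induction on $|D|$. We may assume that no vertex of $D$ commutes with $Y\cup J$, so $u\notin Y^\perp$. Let $D'$ be the component of $u$ in $D\setminus Y^\perp$. Then $J\subset N(D')\subset\st(Y)$. Since $Y$ is good, there is $s\in Y\setminus N(D')$. In particular $D'\neq D$, so there is $t\in D\cap N(D')$, and $t\in Y^\perp$.

The vertex $t$ does not commute with $J$. Hence the factor $A$ of $N(D')$ containing $t$ contains a factor of $J$. As $A\subset Y^\perp$, the sets $D'$ and $\{s\}$ show that $A$ is split. By induction, $D'$ contains a cap with front $A\cup J$. Extend it using the factors $A$ and $Y$ and the vertex $t$.
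\end{proof}

\subsection{Blocks}

Write $H(X)=H\cap W_X$. Suppose that $H(X)\ne1$. A factor $F$ of $X$ is \emph{active in $X$} if $H(X\setminus F)=1$, that is, if $H(X)$ projects injectively to $W_F$. Let $\act(X)$ be the union of the active factors. We call a set $P$ \emph{active} if $H(P)\ne1$ and $\act(P)=P$.

For non-empty sets we write $U\preceq P$ if every factor of $P$ contains a factor of $U$. This is a partial order.

\begin{lemma}\label{lem:active}
Suppose that $H(X)\ne1$.
\begin{enumerate}
\item The set $P=\act(X)$ is active. Its factors are non-spherical and are active in $\st(P)$.
\item If $P\subset X$ is active, then $P\preceq\act(X)$. If moreover $X\not\subset\st(P)$, then some factor of $\act(X)$ properly contains a factor of $P$.
\item If $P$ is active, $X\subset\st(P)$ and $F$ is a factor of $P$, then $F\cap\act(X)$ is non-spherical. If $F\subset X$, then $F\subset\act(X)$.
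\end{enumerate}
\end{lemma}
\begin{proof}
Two non-trivial normal subgroups of a subgroup of $H$ intersect non-trivially, since otherwise they commute and give $\BZ^2$. The group $H(P)$ is the intersection of the normal subgroups $H(X\setminus F)$ of $H(X)$ over the inactive factors $F$. Hence $H(P)\ne1$. For an active factor $F$, the groups $H(P)$ and $H(\st(P)\setminus F)$ are normal in $H(\st(P))$ and intersect trivially, so the second is trivial. As $H$ is torsion-free, (1) follows.

In (2), every active factor of $X$ meets $P$ because $H(P)\ne1$, and so it contains a factor of $P$. If none of these inclusions is proper, then $\act(X)\subset P$. Since $P$ is active and $H(\act(X))\neq1$, we get $\act(X)=P$, and hence $X\subset\st(P)$.

In (3), the non-trivial group $H(\act(X))$ projects injectively to $W_{F\cap\act(X)}$. If $F\subset X$, then $F$ is a factor of $X$ and $H(X\setminus F)=1$.
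\end{proof}

We say that $H$ \emph{enters} a vertex $v$ if some element of $H$ has a reduced word beginning with $v$.

\begin{lemma}\label{lem:enter}\
\begin{enumerate}
\item If $H(Y)\not\subset W_X$, then for some $g\in W_X$ the group $g^{-1}Hg$ enters a vertex of $Y\setminus X$.
\item If $H$ enters a vertex $v\in D$ and $H(V\setminus D)\ne1$, then $H(N(D))\ne1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $h\in H(Y)\setminus W_X$ as $gdg'$, where $g,g'\in W_X$ and $d$ is the shortest element of $W_XhW_X$. Then $1\ne d\in W_Y$, and a reduced word for $d$ begins with some $v\in Y\setminus X$. As $d$ is the shortest element of $dW_X$, the element $g^{-1}hg=d(g'g)$ also has a reduced word beginning with $v$.

(2) In the Bass--Serre tree of \eqref{eq:split}, let $e$ be the edge fixed by $W_{N(D)}$ and let $o$ be its endpoint fixed by $W_{V\setminus D}$. Let $h\in H$ have a reduced word beginning with $v$. As $p$ runs through the non-empty prefixes of this word, consecutive edges $pe$ are equal or adjacent, and none of them equals $e$. The first one lies on the side of $e$ opposite to $o$. Hence $e$ separates $o$ from $ho$.

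Suppose that $H(N(D))=1$, and collapse all edges outside $He$. Then $H$ acts on a tree with trivial edge stabilisers. Being non-cyclic and freely indecomposable, it fixes a vertex. The image of $o$ is the only vertex fixed by $H(V\setminus D)$, so it is fixed by $h$. This is a contradiction.
\end{proof}

\begin{defn}
A \emph{block} is an active set $P$ such that each factor $F$ of $P$ is split, or is good and satisfies $H(F^\perp)\ne1$. A \emph{region} of $P$ is a component $D$ of $\Gamma\setminus\st(P)$. It is \emph{full} if $P\subset N(D)$.

A vertex $v\notin P$ \emph{touches} $P$ if it commutes with a non-spherical irreducible subset of each factor of $P$. A connected set $D$ is \emph{capped for} $P$ if, for each factor $F\subset N(D)$ of $P$, it contains a cap with front $K$ such that $F\subset K\subset N(D)$ and $K$ meets every factor of $P$ in a non-spherical set.
\end{defn}

All factors of a block are good. Conjugating $H$ by an element of $W_{\st(P)}$ preserves both the property that $P$ is a block and the conditions $H(F^\perp)\ne1$ for its factors.

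\begin{lemma}\label{lem:region}
If $D$ is a non-full region of a block $P$, then every non-spherical factor $Z$ of $N(D)$ is split.
\end{lemma}
\begin{proof}
It suffices to find a vertex of $Z^\perp$ remote from $D$. Choose a factor $Y$ of $P$ and $y\in Y\setminus N(D)$. Then $D$ misses $\st(Y)$, and $N(D)\subset\st(Y)$. If $Z\subset Y^\perp$, take $y$. Otherwise $Z\subset Y$. If $Y$ is split, use Lemma \ref{lem:good}(1). If $H(Y^\perp)\ne1$, then $Y^\perp\not\subset\st(P)$, because $Y$ is active in $\st(P)$. Any vertex of $Y^\perp\setminus\st(P)$ is remote from $D$.
\end{proof}

\begin{prop}\label{prop:cap}
Let $C$ be connected and put $M=N(C)$. Suppose that all non-spherical factors of $M$ are split, that $H(M)\ne1$, and that $H$ enters a vertex of $C$. Then $C$ contains a cap with front $K$, where $\act(M)\subset K\subset M$.
\end{prop}

We prove this by induction on $|C|$ in the next subsection.

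\subsection{The extremal argument}

We treat two situations at once.
\begin{itemize}
\item The set $C$ is as in Proposition \ref{prop:cap}, and the proposition is known for smaller sets. We put $P_0=\act(M)$, computed for the given conjugate. This set remains fixed when $H$ changes.
\item We have $C=V$ and $M=\emptyset$, and the proposition is known in general.
\end{itemize}
A set $P$ is \emph{admissible} if $P\subset N[C]$ and, when $C\ne V$, also $P_0\preceq P$. A vertex $v\in N[C]$ is \emph{marked} for $P$ if $H$ enters $v$ or $v$ touches $P$.

Suppose that $U\preceq P$, that the factors of $U$ are non-spherical, and that $S\subset\st(U)$. An irreducible subset of $S$ containing a factor of $U$ is equal to that factor. Therefore:
\begin{itemize}
\item[(a)] every vertex of $S\setminus P$ touches $P$;
\item[(b)] a factor $F$ of $P$ contained in $S$ is a factor of $U$, and so $S\subset\st(F)$;
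\item[(c)] no irreducible subset of $S$ properly contains a factor of $P$.
\end{itemize}
In particular, these statements hold for $S=M$ and admissible $P$.

\begin{lemma}\label{lem:capped}
Let $P$ be an admissible block meeting $C$. Then every non-full region $D$ of $P$ which contains a marked vertex is capped for $P$.
\end{lemma}
\begin{proof}
If some vertex of $D$ touches $P$, apply Lemma \ref{lem:triangle}. Otherwise $D$ misses $M$ by (a), and $H$ enters a vertex of $D\cap N[C]$. So $D\subset C$, and $D\ne C$ since $P$ meets $C$. By Lemmas \ref{lem:enter}(2) and \ref{lem:region}, Proposition \ref{prop:cap} applies to $D$. We conclude by Lemma \ref{lem:active}(3).
\end{proof}

\begin{defn}
A \emph{base} is a triple $(D_0,S,U)$ of one of two kinds. The \emph{outer} base, defined when $C\ne V$, is $(V\setminus N[C],M,P_0)$. In an \emph{inner} base, $U$ is a non-empty set with non-spherical factors, $D_0$ is connected and capped for $U$, and $S=N(D_0)\subset N[C]\cap\st(U)$.

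A \emph{position} consists of a conjugate $H$, a base, and an admissible block $P$ for $H$ with $U\preceq P$ and $P\cap D_0=\emptyset$, such that:
\begin{itemize}
\item[(P1)] every factor $F\not\subset S$ of $P$ meets $C$ and satisfies $H(F^\perp)\ne1$;
\item[(P2)] if $P\subset S$, then some full region of $P$ disjoint from $D_0$ contains a marked vertex.
\end{itemize}
\end{defn}

For both kinds of base, $N(D_0)\subset S\subset\st(U)$. Thus a connected set missing $S$ is contained in $D_0$ or remote from it. Moreover, if $F$ misses $D_0$ and $F\not\subset S$, then $\st(F)$ misses $D_0$.

\begin{lemma}\label{lem:root}
Let $(D_0,S,U)$ be a base, and let $P$ be an admissible block with $U\preceq P$ and $P\cap D_0=\emptyset$. Let $D$ be a region of $P$ which is capped for $P$. Suppose that $P$ has factors $A,B$ with
$$
A\subset N(D),\quad A\not\subset S,\quad B\subset S,\quad B\not\subset N(D).
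$$
Then $C\ne V$, and $C$ contains a cap with front $M$.
\end{lemma}
\begin{proof}
The set $D$ misses $\st(B)$, which contains $S$ by (b). Also $D\not\subset D_0$, since $A\subset N(D)$. Hence $D$ is remote from $D_0$. Take a cap in $D$ with front $K'$, where $A\subset K'\subset\st(P)$ and $K'\cap B$ is non-spherical. Let $A^\circ\subset A$ be a factor of $U$.

Suppose that there is $u\in S\setminus\st(A)$. Then $u$ commutes with $K=B\cup A^\circ$. It is remote from $D$, since $D\cap S=\emptyset$ and $N(D)\subset\st(A)$. As $A$ is good, some $t\in A$ is remote from $u$. Extend the cap to a cap in $D\cup\{t\}$ with front $K$, and glue it to $u$. This gives a chain, a contradiction.

So $S\subset\st(A)\cap\st(B)$. Choose $t\in A\setminus S$; then $D\cup\{t\}$ is remote from $D_0$. Suppose that the base is inner. By (b), $D_0$ contains a cap with front $K$ such that $B\subset K\subset S$ and $K\cap A^\circ$ is non-spherical. Extension and gluing again give a chain. Hence the base is outer and $D\cup\{t\}\subset C$. Extension now gives a cap with front $M$.
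\end{proof}

\begin{lemma}\label{lem:main}
If there is a position, then $C\ne V$ and $C$ contains a cap with front $M$.
\end{lemma}
\begin{proof}
Assume that the conclusion fails, so that the hypotheses of Lemma \ref{lem:root} never hold. Choose a position in which $P$ is maximal for $\preceq$. Subject to this, let $S$ contain as many factors of $P$ as possible.

\medskip
\emph{Step 1. No full region $D\not\subset D_0$ of $P$ contains a marked vertex.}

Suppose that $D$ contains a marked vertex $v$. If $D$ meets $S$, we choose $v\in S$, which is possible by (a). Otherwise $D$ is remote from $D_0$. As the factors of $P$ are good and $v\notin\st(P)$, we have $P\not\subset N(v)$. Let $D_1$ be a maximal connected subset of $D$ containing $v$ such that $P\not\subset N(D_1)$. Call a factor of $P$ \emph{missed} if it is not contained in $N(D_1)$.

For $x\in D\cap N(D_1)$, maximality gives $P\subset N(D_1\cup\{x\})$. By goodness, $x$ commutes with every missed factor. The other vertices of $N(D_1)$ lie in $\st(P)$. Thus $N(D_1)\subset\st(Y)$ for each missed factor $Y$. Fix a missed factor $Y$ and a vertex $y\in Y\setminus N(D_1)$, and put
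$$
X=P\cup N(D_1),\qquad P^+=\act(X).
$$
The missed factors are factors of $X$. The other factors of $X$ lie in $N(D_1)$ and commute with $y$, so the non-spherical ones are split. Hence $P^+$ is a block.

We check that $X\subset N[C]$ and $X\cap D_0=\emptyset$. If $Y$ meets $C$, then $X\subset\st(Y)\subset N[C]$. If not, then $Y\subset M\subset\st(Y)$ by (b). In that case $D_1$ misses $M$, so $D_1\subset C$ and again $X\subset N[C]$. For the second claim, if $v\in S$ then $Y\not\subset S$ by (b), and so $\st(Y)$ misses $D_0$. If $v\notin S$, then $D_1$ is remote from $D_0$.

Since $D_1\ne D$, the set $N(D_1)$ meets $D$, so $X\not\subset\st(P)$. By Lemma \ref{lem:active}(2), we have $P\prec P^+$, and some factor $A$ of $P^+$ properly contains a factor of $P$. Then $A\subset N(D_1)$. By (c), $A\not\subset S$ and $A$ meets $C$. Note that $v$ is marked for $P^+$. We consider three cases.

\smallskip
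\emph{Case 1: some missed factor lies in $P^+$.} Then $D_1$ is a non-full region of $P^+$. It is capped for $P^+$ by Lemma \ref{lem:capped}. No missed factor $B\subset P^+$ lies in $S$, since otherwise Lemma \ref{lem:root} would apply to $P^+$, $D_1$, $A$ and $B$. So these factors meet $C$ and satisfy $H(B^\perp)\ne1$, by (P1). Therefore $P^+$, with the base $(D_1,N(D_1),P^+)$, is a position. This contradicts the maximality of $P$.

In the remaining cases $P^+\subset N(D_1)$ and $Y\subset(P^+)^\perp$.

\smallskip
\emph{Case 2: no vertex of $D_1$ commutes with $P^+$.} Then $D_1$ is a full region of $P^+$. Let $D_2$ be the component of $y$ in $\Gamma\setminus N(D_1)$. The vertex $y$ is a cap with front $P^+$, so $(D_2,N(D_2),P^+)$ is a base. With this base $P^+$ is a position, since $D_1$ and $v$ satisfy (P2). This is again a contradiction.

\smallskip
\emph{Case 3: some $w\in D_1$ commutes with $P^+$.} Let $Z$ be the factor of $(P^+)^\perp$ containing $y$ and $w$. It is good by Lemma \ref{lem:good}(2), and $H(Z^\perp)\supset H(P^+)\ne1$. Since $Z\subset A^\perp$, it lies in $N[C]$ and misses $D_0$. It properly contains $Y$, so by (c) it meets $C$ and is not contained in $S$.

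As $P\subset\st(P^+)\subset\st(Z)$, the factors of $P\cup Z$ are $Z$ and some factors of $P$. Since $w\notin\st(P)$, Lemma \ref{lem:active}(2) shows that $Z\subset\act(P\cup Z)$ and $P\prec\act(P\cup Z)$. With the original base, $\act(P\cup Z)$ is a position. This contradiction completes Step 1.

\medskip
\emph{Step 2.} By Step 1 and (P2), some factor $A$ of $P$ is not contained in $S$. By (P1), $A$ meets $C$ and $H(A^\perp)\ne1$. As $A$ is active in $\st(P)$, the group $H(A^\perp)$ is not contained in $W_{\st(P)}$. By Lemma \ref{lem:enter}(1), after conjugation by an element of $W_{\st(P)}$, the group $H$ enters a vertex $v\in A^\perp\setminus\st(P)$. We still have an extremal position, and $v\in N[C]\setminus D_0$.

Let $D$ be the region of $P$ containing $v$, so that $A\subset N(D)$. By Step 1 it is not full, and by Lemma \ref{lem:capped} it is capped for $P$. Since Lemma \ref{lem:root} does not apply, every factor of $P$ contained in $S$ lies in $N(D)$. Hence $P$, with the base $(D,N(D),P)$, is a position. The set $N(D)$ contains more factors of $P$ than $S$ does, contrary to our choice.
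\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{prop:cap}}]
If a vertex of $C$ commutes with $P_0$, it is a cap with front $P_0$. Otherwise $C$ is a full region of the block $P_0$. Then $P_0$, with the outer base, is a position, and Lemma \ref{lem:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:free}}]
The hypothesis passes to subsets of $V$. So we may assume that $G$ embeds in no $W_X$ with $X\ne V$. By Lemma \ref{lem:active}(1), $V$ is irreducible. Hence $\st(P)\ne V$ whenever $\emptyset\ne P\ne V$. If $V$ is a clique, then it is spherical or affine, and $G$ is cyclic. So $V$ is not a clique. We construct a position for $C=V$, which contradicts Lemma \ref{lem:main}.

Consider triples $(H,E,b)$ with the following properties: $E$ is connected, $H$ enters a vertex of $E$, $H(N(E))\ne1$, the non-spherical factors of $N(E)$ are split, and $b$ is a vertex which is remote from $E$ and commutes with $P=\act(N(E))$.

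Such triples exist. Choose $b$ with $N[b]\ne V$. The group $G$ fixes no vertex in the tree of \eqref{eq:split} for $D=\{b\}$, so some edge stabiliser is non-trivial. Thus $H(N[b])\ne1$ for some $H$. By Lemma \ref{lem:enter}(1), we may assume that $H$ also enters a vertex of a component $E$ of $\Gamma\setminus N[b]$. Then $H(N(E))\ne1$ by Lemma \ref{lem:enter}(2). Since $N(E)\subset N(b)$, the non-spherical factors of $N(E)$ are split. They commute with $b$ because there are no belts.

Choose a triple for which $P$ has as many factors as possible and, subject to this, $|P|$ is minimal. The set $P$ is a block. We use the following observation. Suppose that a full region $D$ of $P$ contains a vertex entered by $H$, and that $b'\in P^\perp$ is remote from $D$. Let $D_0$ be the component of $b'$ in $\Gamma\setminus N(D)$. Then $P$, with the base $(D_0,N(D_0),P)$, is a position.

If $E$ misses $P^\perp$, the observation applies to $E$ and $b$. So let $w\in E\cap P^\perp$, and let $Z$ be the factor of $P^\perp$ containing $b$ and $w$. It is good by Lemma \ref{lem:good}(2), and $H(Z^\perp)\ne1$. After conjugation by an element of $W_{\st(P)}$, the group $H$ enters a vertex of a region $D$ of $P$. Since $D$ misses $N(E)$, some $b'\in\{b,w\}$ is remote from $D$. By the observation, we may assume that $D$ is not full.

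By Lemmas \ref{lem:enter}(2) and \ref{lem:region}, $H(N(D))\ne1$ and the non-spherical factors of $N(D)$ are split. Put $P_1=\act(N(D))$. Each factor of $P_1$ lies in a factor of $P$ or in $P^\perp$. By Lemma \ref{lem:active}(3), every factor of $P$ contains a factor of $P_1$. So either $P_1$ has more factors than $P$, or $P_1\subset P\cap N(D)\subsetneq P$. If $P_1$ missed $Z$, then $b'$ would commute with $P_1$, and $(H,D,b')$ would contradict our choice.

Hence $P_1$ meets $Z$, and so $Z$ is active in $N(D)\cup Z$. Thus $P'=\act(N(D)\cup Z)$ is a block, and all its factors other than $Z$ lie in $N(D)$. Since $b'\in Z\setminus N(D)$, the set $D$ is a non-full region of $P'$. It is capped for $P'$ by Lemma \ref{lem:capped}. Therefore $P'$, with the base $(D,N(D),P')$, is a position.
\end{proof}

\section{Surface subgroups and universal equivalence}\label{sec:cons}

We now combine the results of the previous two sections.

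\begin{thm}\label{thm:main}
For a Coxeter system $(W,V)$ the following are equivalent:
\begin{enumerate}
\item $W$ contains a surface group;
\item $W$ has a finitely generated subgroup which does not contain $\BZ^2$ and is not virtually free;
\item $(W,V)$ contains a simplex, a belt or a chain.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (1) implies (2). Given a subgroup as in (2), its intersection with $W^0$ is finitely generated, torsion-free and not free. By Grushko's theorem, it has a non-cyclic freely indecomposable free factor. So (3) follows from Theorem \ref{thm:free}. Finally, (3) implies (1) by Propositions \ref{prop:simplex}, \ref{prop:belt} and \ref{prop:chain}.
\end{proof}

\begin{cor}\label{cor:alg}
There is an algorithm that decides whether a given Coxeter group contains a surface group. If it does not, then all its hyperbolic subgroups are virtually free.
\end{cor}
\begin{proof}
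Spherical and affine sets are recognised from their classification, and chains have length less than $|V|$. So condition (3) is checked by a finite search. Hyperbolic groups are finitely generated and do not contain $\BZ^2$.
\end{proof}

\begin{cor}\label{cor:racg}
A right-angled Coxeter group contains a surface group if and only if its commutation graph is not weakly chordal or contains a chain.
\end{cor}
\begin{proof}
A right-angled system has no simplex. An induced cycle of length at least $5$ is a belt, with $Y$ a pair of non-adjacent vertices. The complement of a cycle $v_1,\dots,v_k$ with $k\ge5$ is a belt, with $D=\{v_2,v_k\}$, $D'=\{v_1\}$ and $Y=\{v_3,\dots,v_{k-1}\}$.

Conversely, Hayward \cite{Hay} proved that if a minimal separator of a weakly chordal graph has connected complement, then each component left by its removal contains a vertex adjacent to the whole separator. Applied to the subgraph induced on $D\cup Y\cup D'$, this shows that a weakly chordal graph has no belt.
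\end{proof}

By \eqref{eq:K}, the sets $A_1$ and $B_1$ of a chain have at least three vertices each and contain neither $t_0$ nor $s_{n+1}$. So a chain has at least eight vertices, as stated in the introduction.

\begin{cor}\label{cor:univ}
If $\Th_\exists(\GG(\Delta))\subset\Th_\exists(\GG(\Lambda))$ and $\GG(\Delta)$ contains a surface group, then so does $\GG(\Lambda)$. In particular, of two universally equivalent pc groups, either both contain a surface group or neither does.
\end{cor}
\begin{proof}
By \cite[\S4]{CR}, the hypothesis on the theories implies that $\GG(\Delta)$ embeds, for some $k$, in the graph product of copies of $\BZ^k$ over $\Lambda$. Graph products whose corresponding vertex groups have isomorphic subgroups of the same finite index are commensurable \cite{JS}. So this group is commensurable with the graph product $W_k$ of copies of $D_\infty^k$ over $\Lambda$, and $\GG(\Lambda)$ is commensurable with $W_1$. It suffices to show that if $W_k$ contains a surface group, then so does $W_1$.

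The group $W_k$ is a right-angled Coxeter group. Over each vertex of $\Lambda$ it has a \emph{fibre} of generators, consisting of $k$ mutually commuting remote pairs. A long induced cycle, or its complement, meets each fibre in at most one vertex, and so gives the same subgraph of $\Lambda$. By Corollary \ref{cor:racg}, it remains to consider a chain for $W_k$.

Let $\pi$ identify the $k$ pairs in each fibre. It preserves remoteness, and it preserves commutation between different fibres. The irreducible set $A_i$ has at least three vertices, so it is not contained in a fibre. Hence every fibre meeting $A_i$ is remote from some vertex of $A_i$, and therefore misses $A_i^\perp$. The same holds for $B_i$. Thus $\pi(A_i)$ and $\pi(B_i)$ are distinct factors of $\pi(K_{i-1}\cup K_i)$, and (C1) and (C3) are preserved.

The set $S_0$ is connected, has at least two vertices and is remote from $t_0$. So it misses the fibre of $t_0$ and is remote from that whole fibre. By \eqref{eq:K}, this fibre misses $K_0$. Symmetrically, the fibre of $s_{n+1}$ misses $K_n$. Hence (C2) is preserved, and the image under $\pi$ is a chain for $W_1$.
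\end{proof}

\end{document}
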